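# Outer automorphism groups of special groups are of type $F_\infty$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A group $G$ is *special* if it is the fundamental group of a compact special cube complex, or equivalently a convex-cocompact subgroup of a right-angled Artin group [HW]. For a family $\mathcal H$ of subgroups, $\mathrm{Out}(G;\mathcal H^t)$ denotes the group of outer automorphisms that restrict to a conjugation on each member of $\mathcal H$.

**Previous results.** Fioravanti [F1] proved that if $\mathrm{Out}(G)$ is infinite, then it contains an infinite-order Dehn twist, coming from a splitting over a centraliser or a co-cyclic subgroup of one. He conjectured that finitely many such twists virtually generate $\mathrm{Out}(G)$. In [F2] he proved that $\mathrm{Out}(G)$ has finite virtual cohomological dimension. The strongest general result of the kind considered here is in [F3]: $\mathrm{Out}(G;\mathcal H^t)$ is *finitely generated* whenever $\mathcal H$ is a finite family of finitely generated subgroups.

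Finite presentability and higher finiteness were known only for particular classes. These include toral relatively hyperbolic groups [GL3], and right-angled Artin groups relative to standard subgroups [DW] or to cyclic subgroups ([Da]; see also [Co]).

**New results.** A group has *type $F_\infty$* if it has a classifying space with finitely many cells in each dimension.

**Theorem A.** *Let $G$ be special and let $\mathcal H$ be a finite, possibly empty, family of finitely generated subgroups. Then $\mathrm{Out}(G;\mathcal H^t)$ is of type $F_\infty$. In particular, $\mathrm{Out}(G)$ is finitely presented. The same holds for $\mathrm{Aut}(G)$, and for the pointwise stabiliser in $\mathrm{Aut}(G)$ of any finitely generated subgroup.*

**Theorem B.** *The group $\mathrm{Out}(G;\mathcal H^t)$ is virtually generated by finitely many automorphisms of the following kinds, all defined by (possibly trivial) splittings relative to $\mathcal H$:*

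1. *automorphisms that restrict to a conjugation on each vertex group of a splitting whose edge groups are conjugates of one centraliser;*
2. *extensions of mapping classes of a quadratically hanging vertex group whose fibre is a centraliser;*
3. *automorphisms of $G=C*_{C_0}W$ that are the identity on $W$, preserve $C$, and are the identity on $C$ modulo its centre. Here $C$ is the centraliser of an element and $C/C_0$ is free abelian.*

Dehn twists cannot replace these generators, even in the coarse-median preserving subgroup $\mathrm{Out}_{\rm cmp}(G)$.

**Proposition C.** *There is a finite-index subgroup $G\le F_2\times F_2$ for which the group generated by all Dehn twists meets $\mathrm{Out}_{\rm cmp}(G)$ in a subgroup of infinite index.*

This disproves the virtual generation statement in part (1) of the Conjecture in [F1]. It is also incompatible with [F3, Theorem D] as stated there. The example applies to $F_2$ the mechanism that [F3] found for $\mathbb Z^2$. We use no result of [F3], so finite generation is proved anew. We do not claim that $\mathrm{Out}(G)$ virtually has a *finite* classifying space.

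**Outline.** We first split off mapping class groups by enlarging $\mathcal H$ (§5). We then construct finitely many normal subgroups from canonical splittings (§§6–7). Their product has finite index (§8) and is of type $F_\infty$ (§9).

The obstacle identified in [F1] is that shortening one tree may lengthen another. We allow such lengthening by a bounded factor, and in exchange make the first length *bounded*. Combining canonical splittings with a Bestvina–Paulin limit follows Guirardel and Levitt's treatment of relatively hyperbolic groups. Deducing finiteness from a subnormal series follows [GL3, DW].

## 2. Conventions and quoted results

Fix a convex-cocompact subgroup $G\le A_\Gamma$ and a family $\mathcal H$ as in Theorem A. We write $Z(\cdot)$ and $N(\cdot)$ for centralisers and normalisers in $G$, $H'$ for the commutator subgroup, and $\mathrm{ad}(g)$ for conjugation by $g$.

Type $F_\infty$ is a commensurability invariant. If $M\lhd E$ is of type $F_\infty$, then $E$ is of type $F_\infty$ if and only if $E/M$ is [Ge, §7.2].

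### Trees

Unless called $\mathbb R$-trees, trees are simplicial, without inversions, and not necessarily minimal. **All $G$-trees are relative to $\mathcal H$**, meaning that the members of $\mathcal H$ are elliptic. A tree is *over* a family if its edge groups belong to that family.

A tree $T$ *dominates* $T_1$ if the vertex groups of $T$ are elliptic in $T_1$. If $T_1$ is minimal, each of its edge groups then contains an edge group of $T$.

Let $V$ be a vertex group of a $G$-tree $J$. A $V$-tree is *admissible* if the incident edge groups, and the conjugates of members of $\mathcal H$ lying in $V$, are elliptic in it. We can blow up $J$ using any admissible $V$-tree.

**(T1)** Suppose the edge groups of $T_1$ are elliptic in $T_2$. Blow up each vertex of $T_1$ to the minimal subtree of its stabiliser in $T_2$, or to a point if the stabiliser is elliptic. The result dominates $T_2$, and subgroups elliptic in both trees remain elliptic [GL4, §2].

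**(T2)** An automorphism of a vertex group $V$ that is conjugation by an element of $V$ on each incident edge group extends to the whole group. The extension acts by conjugation on vertex groups in other orbits [Le, §2].

For a $P$-tree $T$, let $D(T)\le\mathrm{Out}(P)$ consist of the classes that restrict to a conjugation on each vertex group. For a representative $\varphi$, choose elements $g_y$ with $\varphi|_{P_y}=\mathrm{ad}(g_y)$ and $g_{hy}=\varphi(h)g_yh^{-1}$. For an edge $e=(y,y')$, the element $z_e=g_y^{-1}g_{y'}$ centralises $P_e$, and $z_{he}=hz_eh^{-1}$. If $g_x=1$, then
$$\varphi(h)=z_{e_1}\cdots z_{e_k}\,h,\qquad\text{where } e_1\dots e_k=[x,hx].\tag{2.1}$$

### Special groups

Let $X$ be the universal cover of the Salvetti complex of $A_\Gamma$. For $w\in\Gamma$, let $\mathcal T_w$ be the tree dual to the hyperplanes labelled $w$. Let $|g|_w$ be the number of these hyperplanes separating $1$ from $g$, and let $\ell_w$ be translation length in $\mathcal T_w$.

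The *support* $\operatorname{supp}H$ is the set of $w$ such that $H$ contains an element hyperbolic in $\mathcal T_w$. We write $\Delta^\perp$ for the common link of $\Delta\subseteq\Gamma$. An element $x\neq1$ is *irreducible* if its support is not a join, or equivalently if $\langle x\rangle$ is convex-cocompact. "After conjugation" may mean conjugating all of $G$ inside $A_\Gamma$.

**(S1)** The following are in [F1, §§2.3, 3].

- Centralisers are convex-cocompact and closed under taking roots, and their chains have bounded length.
- Intersections and normalisers of convex-cocompact subgroups are convex-cocompact. If two subgroups act cocompactly on intersecting convex subcomplexes, their intersection acts cocompactly on the intersection.
- A convex-cocompact subgroup $H$ is not conjugate to a proper subgroup of itself, and $N(H)$ is virtually $H\times P$ with $P$ convex-cocompact.
- The subgroups $G\cap gA_\Delta g^{-1}$ form finitely many $G$-conjugacy classes.

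**(S2)** Let $H\le A_\Gamma$ have support $\Delta$, with irreducible join factors $\Delta_i$. After conjugation, $H\le\prod A_{\Delta_i}$; let $H_i$ be the projections. Then
$$Z_{A_\Gamma}(H)=\prod Z_i\times A_{\Delta^\perp},$$
where $Z_i$ is the maximal cyclic group containing $H_i$ if $H_i$ is abelian, and $Z_i=1$ otherwise. If $H$ is convex-cocompact, then $H\cap A_{\Delta_i}$ has finite index in $H_i$. These facts follow from Servatius' centraliser theorem and [F1, Lemma 3.5, Remark 3.7]. In particular, commuting conjugate elements of $A_\Gamma$ are equal.

**(S3)** In a minimal $G$-tree with convex-cocompact edge groups, the vertex groups are convex-cocompact [F2, §2.1].

**(S4)** Reduced splittings of $G$ over centralisers have boundedly many edges [F2, Theorem E].

The same bound, with a larger constant, holds for minimal splittings without redundant vertices. Indeed, passing to a reduced splitting collapses subtrees of the quotient graph in which the groups decrease away from a root. Every non-root leaf of such a subtree carries a surviving edge. Along unbranched stretches the groups decrease strictly, so (S1) bounds their length.

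For an arc $\beta$, let $\beta^\delta$ be the arc obtained by removing length $\delta$ from each end.

**(S5)** There is $\epsilon_0>0$ with the following property [F1, Corollary 5.8]. Let $H\le A_\Gamma$ be convex-cocompact, let $\beta\subseteq\mathcal T_w$ be an arc, and let $\delta\le\epsilon_0\,\mathrm{length}(\beta)$. Consider the elements of $H$ that move both ends of $\beta$ by at most $\delta$. Either they all fix $\beta^\delta$, or they all commute with one irreducible $x\in H$ whose axis contains $\beta^\delta$.

**(S6)** Let $E\le H$ be convex-cocompact. Then $Z_H(E)$ has at most $c(H)$ orbits on the $E$-fixed edges of the $H$-minimal subtree of $\mathcal T_w$ [F1, Lemma 3.22(2)].

## 3. Families of centralisers

Let
$$\mathcal F=\{Z(H') : H\le G\text{ non-abelian}\}.$$
For $K\in\mathcal F$, put $S_K=Z(K)'$ and $\Delta_K=\operatorname{supp}S_K$.

**Lemma 3.1.** *The family $\mathcal F$ is $\mathrm{Aut}(G)$-invariant, closed under intersections, and finite up to conjugacy. Let $K\in\mathcal F$ and $\Delta=\Delta_K$.*

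*(a) We have $K=Z(S_K)$. After conjugation, $S_K\le A_\Delta$, $K=G\cap A_{\Delta^\perp}$ and $N(K)\le A_\Delta\times A_{\Delta^\perp}$.*

*(b) If $K$ is not elliptic in a tree, then $S_K$ fixes an edge. If $K$ fixes no edge, then $S_K$ is elliptic.*

*Proof.* In the notation of (S2), let $M\neq1$ be normal in a non-abelian $H_i$, with support $\Lambda$. Then $H_i$ normalises a conjugate of $A_\Lambda$. So $\Delta_i\subseteq\Lambda\cup\Lambda^\perp$, and hence $\Lambda=\Delta_i$. If $M$ were abelian, it would be cyclic and central in $H_i$, forcing $H_i$ to be cyclic.

Consequently $\operatorname{supp}H'=\operatorname{supp}H''$ is the union of the $\Delta_i$ with $H_i$ non-abelian, and
$$Z(H')=Z(H'')=G\cap A_{(\operatorname{supp}H')^\perp}.$$
Finiteness now follows from (S1), and invariance is clear. For subgroups $P,Q$ we get $Z(P')\cap Z(Q')=Z(\langle P',Q'\rangle')$. If $K=Z(H')$, then $H''\le S_K$, so $K=Z(S_K)$. This gives (a).

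If $k\in K$ is hyperbolic in a tree, then $Z(K)$ translates along its axis, so $S_K$ fixes the axis. If $K$ fixes a unique vertex, then $S_K$ fixes it too. This gives (b). ∎

We identify $R_K=N(K)/K$ with the projection of $N(K)$ to $A_\Delta$. It is torsion-free and of type $F_\infty$. It contains $R_K^0=G\cap A_\Delta\le Z(K)$ as a normal subgroup of finite index. By supports, $K$ is the only conjugate of $K$ contained in $N(K)$. We will use the following observation.

**(L)** If an automorphism $\alpha$ of $Q\le R_K$ is trivial modulo $R_K^0$, then $\alpha\times\mathrm{id}$ is an automorphism of the preimage of $Q$ in $N(K)$.

For an irreducible $x\in G$ we have, after conjugation, $Z(x)\le\langle t\rangle\times A_{(\operatorname{supp}x)^\perp}$ with $x\in\langle t\rangle$. Let $K_x$ be the kernel of the projection $Z(x)\to\langle t\rangle$. Then $Z(c)\le Z(x)$ for all $c\in Z(x)\setminus K_x$.

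Call $x$, and also $Z(x)$, *generic* if $K_x$ is a centraliser in $G$, and *exceptional* otherwise. Since commuting conjugates are equal, the normaliser of $Z(x)$ and the normaliser of its centre both equal $Z(x)$.

**Lemma 3.2.** *(a) If $x$ is generic, then $K_x\in\mathcal F$ and $\operatorname{supp}x\subseteq\Delta_{K_x}$. For $\varphi\in\mathrm{Aut}(G)$, we have $\varphi(Z(x))=Z(y)$ for a generic $y$ with $K_y=\varphi(K_x)$.*

*(b) The exceptional centralisers and their images under $\mathrm{Aut}(G)$ form finitely many conjugacy classes.*

*(c) The centre of an exceptional centraliser is elliptic in every $G$-tree in which pointwise stabilisers of lines are centralisers.*

*Proof.* Let $E\lhd C$ be centralisers with $C/E\cong\mathbb Z$. By (S1) and (S2), $C$ is virtually $E\times\langle y\rangle$, where $y$ is irreducible, central in $C$, and has support disjoint from that of $E$.

Suppose that $C=Z(x)$ with $x$ irreducible. If $x\in E$, then $Z(E)\le C$, so $y\in Z(Z(E))=E$, which is false. Hence $x$ is commensurable with $y$, and $E=K_x$. Thus an exceptional centraliser has no co-cyclic subgroup that is a centraliser. This proves (c), since a hyperbolic central element would provide one, namely the kernel of the action on its axis.

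(a) Let $H=Z(K_x)$. The projection of $H$ to the factor containing $x$ is non-abelian, since otherwise $x\in Z(H)=K_x$. Hence $\operatorname{supp}x\subseteq\operatorname{supp}H'$ and $Z(H')=K_x$.

Now take $y$ as above for $\varphi(K_x)\lhd\varphi(Z(x))$. Since $\varphi^{-1}(y)\in Z(x)\setminus K_x$, we get $Z(y)=\varphi(Z(x))$, and then $K_y=\varphi(K_x)$.

(b) Let $x$ be exceptional. Write $\varphi(Z(x))=\bigcap Z(y_i)$, where the $y_i\in G$ are powers of the irreducible components of $\varphi(x)$. After conjugation, $y_i\in A_{\Lambda_i}$ with $\Lambda_i=\operatorname{supp}y_i$.

If $G\cap A_{\Lambda_i}$ were non-cyclic, its centraliser would be $K_{y_i}$. This would cut out a co-cyclic centraliser in $\varphi(Z(x))$, which is impossible. So $\varphi(Z(x))$ has finite index in $G\cap A_{\Lambda\cup\Lambda^\perp}$, where $\Lambda=\bigcup\Lambda_i$. Being closed under roots, it equals this group. Apply (S1). ∎

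Let $O=O(\mathcal H)$ be the subgroup of $\mathrm{Out}(G;\mathcal H^t)$ that fixes the conjugacy class of every member of $\mathcal F$ and of every exceptional centraliser. It has finite index. By Lemmas 3.1 and 3.2(c), it contains $D(T)$ for every $G$-tree $T$ over centralisers.

For $v\in\Gamma$, define the $O$-invariant families
$$\mathcal F_v=\{K\in\mathcal F: v\in\Delta_K\},$$
$$\mathcal Z_v=\{Z(x): x\text{ generic},\ K_x\in\mathcal F_v\}\ \cup\ \{Z(x):x\text{ exceptional},\ v\in\operatorname{supp}x\},$$
and put $\mathcal E_v=\mathcal F_v\sqcup\mathcal Z_v$. The union is disjoint because only the members of $\mathcal Z_v$ have abelian centraliser. Members of $\mathcal F_v$ are elliptic in $\mathcal T_v$. If $x$ is irreducible and $v\in\operatorname{supp}x$, then $Z(x)\in\mathcal Z_v$.

**Lemma 3.3.** *Distinct members $E,C$ of $\mathcal E_v$ intersect in a member of $\mathcal F_v$. If $C=Z(x)$ is generic, then $E\cap C\le K_x$.*

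*Proof.* Suppose that $C=Z(x)$ is generic and $E\cap C\not\le K_x$. Since $E$ is a centraliser, $x\in E$ and $Z(E)\le C$. If $E\in\mathcal F_v$, this gives $S_E\le K_x$, contradicting $v\in\Delta_E$. If $E=Z(y)$, it gives $y\in K_x$. For exceptional $y$ this contradicts $v\in\operatorname{supp}y$. For generic $y$ it contradicts the previous case, applied to $K_x$ and $Z(y)$.

For the first assertion we may therefore replace a generic $Z(x)$ by $K_x$. Two members of $\mathcal F_v$ are handled by Lemma 3.1. The remaining intersections have the form $Z(H)$ with $H=\langle x,S_K\rangle$ or $H=\langle x,y\rangle$, where $K\in\mathcal F_v$ and $x,y$ are non-commensurable irreducibles whose supports contain $v$. All projections $H_i$ are then non-abelian, so $Z(H)=Z(H')\in\mathcal F_v$. ∎

**Lemma 3.4.** *Let $T$ be a $G$-tree over $\mathcal E_v$, and let $E\in\mathcal E_v$. Then $E$ is elliptic unless $E=Z(x)$ with $x$ generic and hyperbolic. For each vertex $y$, the group $G_y\cap E$ equals $E$ or belongs to $\mathcal F_v$.*

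*Proof.* If $K\in\mathcal F_v$ were not elliptic, $S_K$ would fix an edge. But $v\in\operatorname{supp}S_K'$, whereas commutator subgroups of members of $\mathcal E_v$ are elliptic in $\mathcal T_v$.

If $E=Z(x)$ is exceptional, then $x$ is elliptic by Lemma 3.2(c). Any edge fixed by $x$ has stabiliser $E$, by Lemma 3.3. So $E$ is elliptic. If $E$ is generic, it is virtually $K_x\times\langle x\rangle$, so it is elliptic when $x$ is.

If $E$ is elliptic, then $G_y\cap E$ is the intersection of $E$ with the edge groups between $y$ and $\mathrm{Fix}(E)$, and Lemma 3.3 applies. Otherwise $G_y\cap E=G_y\cap K_x$. ∎

## 4. Length estimates

We write $a\lesssim b$ for $a\le c(1+b)$, with $c$ independent of the automorphism under consideration. **Inequalities involving $w$ are asserted for all $w\in\Gamma$ simultaneously.**

For $H\le G$ with a finite generating set $F\ni1$, put
$$\|\varphi\|_{H,w}=\max_{a,b\in F}\ell_w(\varphi(ab)),\qquad \|\varphi\|_w=\|\varphi\|_{G,w}.$$

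**Lemma 4.1.** *If $\varphi(H)$ lies in a fixed convex-cocompact subgroup $V$, there is $g\in V$ with $|g^{-1}\varphi(a)g|_w\lesssim\|\varphi\|_{H,w}$ for all $a\in F$.*

*Proof.* Write $\varphi(F)=\{h_1,\dots,h_k\}$. The set $\mathrm{Min}(h_i)\subseteq X$ is convex, and it projects onto the axis or the fixed tree of $h_i$ in $\mathcal T_w$ (see [F1, §3.1]). So at most $\ell_w(h_ih_j)/2$ hyperplanes labelled $w$ separate $\mathrm{Min}(h_i)$ from $\mathrm{Min}(h_j)$.

Let $p_0=1$, and let $p_i$ be the gate of $p_{i-1}$ in $\mathrm{Min}(h_i)$. A hyperplane separating $p_k$ from $\mathrm{Min}(h_i)$ separates $\mathrm{Min}(h_i)$ from $\mathrm{Min}(h_j)$ for some $j>i$. Hence $p_k$ satisfies the required displacement bounds. Project $p_k$ to a $V$-cocompact convex subcomplex, and then move a bounded distance to an element $g\in V$. ∎

In particular, $\|\varphi\|_{H_1,w}\lesssim\|\varphi\|_{H,w}$ for $H_1\le H$, and the choice of $F$ is immaterial. Moreover, only finitely many outer automorphisms have all $\|\varphi\|_w$ below a given bound.

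**Lemma 4.2.** *Let $E\le V$ be convex-cocompact. For each finite generating set $F$ of $E$ and each $\gamma\in V$, there is $\gamma_1\in\gamma Z_V(E)$ with*
$$|\gamma_1|_w\lesssim\delta_w:=\max_{a\in F}\big(|a|_w+|\gamma a\gamma^{-1}|_w\big).$$
*The constant is independent of $F$ and $\gamma$.*

*Proof.* Take $\gamma_1$ shortest in its coset, and put $p=\gamma_1^{-1}$. Let $\beta\subseteq\mathcal T_w$ join the images of $1$ and $p$. Each $a\in F$ moves both ends of $\beta$ by at most $\delta_w$. We may assume that $\delta_w\le\epsilon_0\,\mathrm{length}(\beta)$.

By (S5), $\beta^{\delta_w}$ lies either in the fixed tree of $E$, or in an axis that is the minimal subtree of $E$. In both cases $Z_{A_\Gamma}(E)$ acts cocompactly on this subtree, by (S6) or (S5) respectively. The subtree depends only on $E$ and $w$.

Fix a $Z_{A_\Gamma}(E)$-cocompact convex subcomplex $Y_1\ni1$ whose projections contain all these subtrees. Fix also a $V$-cocompact convex subcomplex $Y_2\ni1$. The gate $q$ of $p$ in $Y_1$ lies on a geodesic from $1$ to $p$. So $q\in Y_1\cap Y_2$, and $q$ is within a uniform distance $c$ of some $z\in Z_V(E)$. By minimality,
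$$d(1,p)\le d(z,p)\le c+d(1,p)-d(1,q).$$
Every hyperplane of $\beta^{\delta_w}$ crosses $Y_1$, so it separates $1$ from $q$. Hence $\beta^{\delta_w}$ has length at most $c$. ∎

**Corollary 4.3.** *Let $E\le G$ be convex-cocompact, with a fixed finite generating set $F$. If $\varphi(E)=\gamma E\gamma^{-1}$, there is $\gamma_1\in\gamma E\,Z(E)$ with $|\gamma_1|_w\lesssim\max_{a\in F}|\varphi(a)|_w$.*

*Proof.* By Lemma 4.1, we can change $\gamma$ within $\gamma E$ so that the generating set $\gamma^{-1}\varphi(F)\gamma$ of $E$ satisfies this bound. Apply Lemma 4.2 to that set. ∎

**Lemma 4.4.** *Let $P\le G$ act cocompactly on a tree $T$ with convex-cocompact vertex and edge groups. Suppose that $\varphi\in\mathrm{Aut}(P)$ preserves $T$ and acts trivially on $T/P$. Then there is $m\in D(T)$ with*
$$\|\varphi m\|_{P,w}\lesssim\max_{y\in T/P}\|\varphi\|_{P_y,w}.$$

*Proof.* Call an element *short* if its $w$-lengths satisfy this bound. By [BJ], $\varphi$ is induced by an automorphism of the graph of groups. This consists of automorphisms $\varphi_y$ and $\varphi_e$ of the vertex and edge groups, together with an element $\gamma_e\in P_y$ for each oriented edge $e$ at $y$. These satisfy
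$$\varphi_y\iota_e=\mathrm{ad}(\gamma_e)\,\iota_e\varphi_e,$$
where $\iota_e$ is the edge inclusion.

We may change the $\varphi_y$ and $\varphi_e$ by inner automorphisms, adjusting the $\gamma_e$ accordingly. By Lemma 4.1, we may thus assume that they send generators to short elements. By Lemma 4.2, the displayed equations have short solutions $\gamma_e'$.

The data $(\varphi_y,\varphi_e,\gamma'_e)$ define an automorphism sending generators of $P$ to short elements. It differs from $\varphi$ by an element of $D(T)$. ∎

## 5. Removing surfaces

A *star tree at $N\le G$* is a $G$-tree with a vertex $y$ of stabiliser $N$, such that every edge has exactly one endpoint in $Gy$ and every member of $\mathcal H$ fixes a vertex outside $Gy$.

**Lemma 5.1.** *If $N$ is finitely generated, there is a cocompact star tree $\Lambda_N$ with finitely generated edge groups and the following property. Each of its edge groups at $y$ fixes an edge at $y$ in every star tree at $N$.*

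*Proof.* If $N$ fixes an edge in every star tree, use the trivial amalgam $N*_NG$. Assume this is not the case.

Let $J$ be a JSJ tree over all subgroups of conjugates of $N$, relative to $\mathcal H\cup\{N\}$, with finitely generated edge groups [GL4, Theorem 2.20]. Choose it with the fewest edge orbits. All the permitted edge groups are universally elliptic, so $J$ dominates every star tree. Let $x\in J$ be a vertex fixed by $N$.

Let $T$ be any star tree in which $N$ fixes only $y$. An equivariant map $J\to T$ sends $x$ to $y$, so $G_x=N$. Suppose that a neighbour $x_1$ of $x$ also maps to $y$. Then $x_1\notin Gx$ and $G_{x_1}\le G_x$. Collapsing this orbit of edges gives a JSJ tree with fewer edge orbits, a contradiction. So each edge group at $x$ fixes an edge at $y$.

Now collapse the edges of $J$ that miss $Gx$, and subdivide those with both endpoints in $Gx$. If $H\in\mathcal H$ fixes no vertex outside $Gx$, conjugate it into $N$ and attach an orbit of pendant edges with stabiliser $H$. Such an $H$ fixes an edge at $y$ in every star tree. ∎

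Let $K\in\mathcal F$. A $G$-tree is *$K$-cyclic* if each edge group is conjugate to some $E$ with $K\le E\le N(K)$ and $E/K$ cyclic, possibly trivial. It is *$K$-free* if each edge group is conjugate to $K$. Consider the following property of $\mathcal H$.

**(NS$_K$)** Let $V$ be finitely generated with $K\le V\le N(K)$. Suppose that $V$ is elliptic in all $K$-free trees and that $V/K$ is not virtually abelian. Then the $V$-stabiliser of any edge in the $V$-minimal subtree of a $K$-cyclic tree is elliptic in every $K$-cyclic tree.

**Proposition 5.2.** *It suffices to prove the statements about $\mathrm{Out}(G;\mathcal H^t)$ in Theorems A and B when (NS$_K$) holds for all $K\in\mathcal F$.*

*Proof.* Fix $K$, and put $N=N(K)$, $R=R_K$ and $R^0=R^0_K$. Let $\mathcal P$ be the family of images in $R$ of the edge groups of $\Lambda_N$ at $y$.

A cyclic splitting of $R$ relative to $\mathcal P$ gives a $K$-cyclic tree: blow up $\Lambda_N$ and collapse the old edges. Conversely, let $T$ be a $K$-cyclic tree with at least one edge. The translates of $Y=\mathrm{Fix}(K)$ cover $T$ and share no edges. Their incidence graph with the vertices of $T$ is a star tree at $N$. By Lemma 5.1, the action of $R$ on $Y$ is relative to $\mathcal P$.

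Thus the cyclic splittings of $R$ relative to $\mathcal P$ are exactly those induced by $K$-cyclic trees. In particular, they are permuted by $O$. The same holds for free splittings and $K$-free trees.

For each Grushko factor of $R$ relative to $\mathcal P$ that is not virtually abelian, take its relative cyclic JSJ tree [GL4, Theorems 2.20 and 6.2]. Its edge groups are infinite cyclic and universally elliptic. Each vertex group that is not universally elliptic is the fundamental group $Q=\pi_1\Sigma$ of a compact hyperbolic surface. The universally elliptic subgroups of $Q$ are exactly the peripheral ones, together with the trivial group.

(The alternative "virtually $\mathbb Z^2$" in the cited theorem cannot occur. All edge groups of a splitting of such a vertex group would be commensurable with an incident edge group, hence universally elliptic.)

The finitely many conjugacy classes of groups $Q$, with their peripheral structures, are permuted by $O$. Let $\hat Q\le N$ be the preimage of $Q$. Choose $h_Q\in(Q\cap R^0)'\le S_K$ representing a filling curve. This is possible because $(Q\cap R^0)'$ is a nontrivial normal subgroup of $Q$.

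We claim that
$$gh_Qg^{-1}\in\hat Q\ \Longrightarrow\ g\in\hat Q.\tag{5.1}$$
Indeed, $h_Q$ is hyperbolic in the $K$-cyclic tree dual to an essential curve of $\Sigma$. The axes of $h_Q$ and $gh_Qg^{-1}$ both lie in $\mathrm{Fix}(K)$, so $g\in N$. Since $h_Q$ fixes only one vertex of the Grushko tree and only one of the JSJ tree, $g\in\hat Q$.

By (5.1), each $\hat Q$ is self-normalising. So a finite-index subgroup of $O$ has a restriction homomorphism
$$\mu\colon O_1\to\prod_Q\mathrm{Mod}(\Sigma).$$

*The image of $\mu$ has finite index.* Consider the group of tuples $(\alpha,r_1,\dots,r_b)$, where $\alpha\in\mathrm{Aut}(Q)$ equals $\mathrm{ad}(r_i)$ on the $i$-th boundary subgroup. The tuples with $\alpha$ trivial modulo $R^0$ and all $r_i\in R^0$ form a finite-index subgroup. Apply (L) and (T2) to $\Lambda_N$, blown up by the Grushko and JSJ trees. This extends each such $\alpha$ to an automorphism of $G$ that acts by conjugation on the members of $\mathcal H$ and on the other groups $\hat Q$.

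*The kernel of $\mu$ has finite index in $O(\mathcal H^+)$*, where $\mathcal H^+=\mathcal H\cup\{\langle h_Q\rangle\}_Q$. An automorphism inducing the identity on $Q$ multiplies elements of $Q\cap R^0$ by elements of $K\cap Z(K)$, so it fixes $h_Q$. Conversely, by (5.1), a class preserving the conjugacy class of $h_Q$ induces a mapping class preserving a filling curve. There are only finitely many such mapping classes.

Mapping class groups are of type $F_\infty$ [Iv]. Hence the theorems for $\mathcal H^+$ imply those for $\mathcal H$.

*The family $\mathcal H^+$ satisfies (NS$_K$).* The $K$-free trees are unchanged, so $V/K$ lies in one of the Grushko factors considered above. A nontrivial minimal cyclic splitting of $Q$ relative to its boundary is dual to a system of curves [GL4, Proposition 5.4], so $h_Q$ is hyperbolic in it. Therefore each $Q$ is elliptic in every $K$-cyclic tree relative to $\mathcal H^+$.

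The JSJ tree thus dominates the induced splitting of the Grushko factor. So each edge group of that splitting contains a JSJ edge group with finite index, and is universally elliptic. This gives (NS$_K$).

Finally, treat the conjugacy classes in $\mathcal F$ in turn, so that no class is conjugate into an earlier one. By Lemma 3.1(b), the elements added after the step for $K$ are elliptic in all $K$-free trees. So the $K$-free trees stay the same, and the class of $K$-cyclic trees can only shrink. Hence (NS$_K$) persists. ∎

**From now until §9, we assume (NS$_K$) for all $K\in\mathcal F$.**

## 6. Canonical splittings

Fix $v\in\Gamma$. Let $\mathcal U_v\supseteq\mathcal F_v$ consist of the members of $\mathcal E_v$ that are elliptic in every tree over $\mathcal E_v$. Call $\mathcal A\subseteq\mathcal U_v$ *closed* if it is conjugation-invariant and contains every member of $\mathcal E_v$ that lies in one of its members.

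Let $\mathcal A$ be closed. By (T1), Lemma 3.4 and (S4), any minimal tree over $\mathcal A$ can be refined to a minimal tree $J_{\mathcal A}$ over $\mathcal A$ that dominates all trees over $\mathcal A$. Its elliptic subgroups depend only on $\mathcal A$. Its vertex groups $V$ are convex-cocompact and satisfy:

**(M)** No edge of a minimal admissible $V$-tree has stabiliser in $\mathcal A$.

Put $D_{\mathcal A}=D(J_{\mathcal A})$. Let $\|\varphi\|_{\mathcal A,w}$ be the maximum of $\|\varphi\|_{V,w}$ over representatives $V$ of the vertex groups.

We take $J_{\mathcal U_v}$ to refine $J_{\mathcal F_v}$. Each vertex group of $J_{\mathcal F_v}$ is then blown up to a minimal tree over $\mathcal Z_v$. Two choices for this tree dominate each other. Since members of $\mathcal Z_v$ are pairwise incomparable, the two choices have the same edge groups.

Let $\mathcal A_v$ consist of $\mathcal F_v$ and these edge groups. This family is closed, $O$-invariant and finite up to conjugacy, and we may take $J_{\mathcal A_v}=J_{\mathcal U_v}$. In particular, $D_{\mathcal A_v}\lhd O$.

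**Lemma 6.1.** *The tree $J_{\mathcal A_v}$ dominates every tree over $\mathcal E_v$.*

*Proof.* Let $V$ be a vertex group of $J_{\mathcal F_v}$. By Lemma 3.4 and (M), its minimal subtree in any $G$-tree over $\mathcal E_v$ is a $V$-tree over $\mathcal Z_v$. It suffices to show that each edge group $C_1$ of such a subtree belongs to $\mathcal U_v$. Collapse the other edge orbits to get a one-edge splitting $T_1$ of $V$ over $C_1$.

Suppose that $C_1\notin\mathcal U_v$. Then $C_1=Z(x_1)$ is generic, and $x_1$ is hyperbolic in a similar one-edge splitting $T_2$ of $V$. The group $K=K_{x_1}$ fixes the axis of $x_1$. Let $C_2\ge K$ be an edge group on that axis.

If $C_2$ were elliptic in $T_1$, then (T1) would give a minimal admissible refinement of $T_2$ over $\mathcal E_v$ that dominates $T_1$. One of its edge groups lies in $C_1$. Being elliptic in $T_2$, it is a proper subgroup of $C_1$, so it belongs to $\mathcal F_v$. This contradicts (M).

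Thus $C_2=Z(x_2)$ is generic, and $K_{x_2}$ fixes an edge of $T_1$. By Lemma 3.3, $K_{x_2}$ contains $K$ and is conjugate into $K$. So $K_{x_2}=K$.

Blowing up $J_{\mathcal F_v}$ by $T_i$ and collapsing the old edges now gives two $K$-cyclic trees. The group $\langle C_1,C_2\rangle\le V\cap N(K)$ is elliptic in all $K$-free trees. Its quotient by $K$ is not virtually abelian, since $x_1,x_2\in R^0_K$ have no commuting nontrivial powers. This contradicts (NS$_K$). ∎

Let $\mathcal A\subseteq\mathcal A_v$ be closed, and let $K$ be a maximal member of $\mathcal A$. Let $\mathcal A^-$ be $\mathcal A$ without the conjugates of $K$. Let $O_{\mathcal A}\le O$ be the finite-index subgroup that fixes each conjugacy class in $\mathcal A$. Then $D_{\mathcal A^-}\le D_{\mathcal A}$ are normal subgroups of $O_{\mathcal A}$.

For $K\in\mathcal F$, let $\mathcal F_{\le K}$ consist of the members of $\mathcal F$ that are conjugate into $K$. It is a closed subfamily of $\mathcal A_v$ for any $v\in\Delta_K$.

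**Proposition 6.2.**

*(a) There is a $G$-tree $T_K$ over conjugates of $K$ with $D_{\mathcal A}=D_{\mathcal A^-}\,D(T_K)$.*

*(b) The group $D_{\mathcal A}/D_{\mathcal A^-}$ is of type $F_\infty$. It is virtually polycyclic if $K\in\mathcal Z_v$.*

*(c) For each $\varphi\in O_{\mathcal A}$ there is $m\in D_{\mathcal A}$ with $\|\varphi m\|_{\mathcal A^-,w}\lesssim\|\varphi\|_{\mathcal A,w}$.*

*(d) If $\mathcal A=\mathcal F_{\le K}$, there is a homomorphism $\rho$ defined on $O$ such that:*

- *$\rho$ kills $D_{\mathcal A^-}$, and its kernel on $D_{\mathcal A}/D_{\mathcal A^-}$ is virtually polycyclic;*
- *$\rho(D(T_1))$ is finite whenever $T_1$ is a tree over conjugates of some $K_1\in\mathcal F$ that contains no conjugate of $K$.*

*Proof.* The group $K$ fixes a unique vertex of $J_{\mathcal A^-}$; let $P$ be its stabiliser. If $gKg^{-1}\le P$, then $g\in P$. In particular, $N=N(K)$ lies in $P$.

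By (M), we obtain $J_{\mathcal A}$ by blowing up this vertex to a minimal $P$-tree $T$ whose edge groups are $P$-conjugates of $K$. If $T$ is a point, all assertions are trivial, so assume it is not.

**Step 1: proof of (a).** Let $T_K$ be $J_{\mathcal A}$ with the old edges collapsed. Restriction to $P$ gives a homomorphism $D_{\mathcal A}\to D(T)$ with kernel $D_{\mathcal A^-}$. By (T2), each element of $D(T)$ extends to $G$, with $z_e=1$ on the old edges in (2.1). This extension lies in $D(T_K)$. This proves (a), and shows that $D_{\mathcal A}/D_{\mathcal A^-}\cong D(T)$.

**Step 2: definition of $\rho$.** Let $Y=\mathrm{Fix}(K)\subseteq T$. The translates of $Y$ cover $T$ and share no edges. The group $R=N/K$ acts cocompactly on $Y$ with trivial edge groups. If $K\in\mathcal Z_v$, then $R=1$.

Let $\Omega$ be the set of $P$-stabilisers of vertices of $Y$ that strictly contain $K$. These are exactly the maximal $J_{\mathcal A}$-elliptic subgroups strictly containing $K$. They fix no edge and are self-normalising, and any two of them intersect in $K$. We identify $\Omega$ with a set of vertices of $Y$. The other vertices of $Y$ lie in no other translate of $Y$.

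Choose representatives $V_1,\dots,V_s$ of the $R$-orbits in $\Omega$, inside a lift of a maximal subtree of $Y/R$. Then
$$R=R_1*\dots*R_s*F,\qquad R_i=(N\cap V_i)/K,$$
where $F$ is free and some $R_i$ may be trivial.

Let $T_c$ be the incidence tree of the translates of $Y$ and the translates of the vertices in $\Omega$. This is a version of the tree of cylinders [GL2]. Its vertices correspond to the $P$-conjugates of $K$ and of the $V_i$, and adjacency is inclusion. So it is invariant under $O_{\mathcal A}$.

Let $\tilde\Xi$ be the group of pairs $(\alpha,\sigma)$, where $\alpha\in\mathrm{Aut}(R)$ and $\sigma$ is an $\alpha$-equivariant permutation of $\Omega$. Let $\Xi$ be its quotient by the image of $R$. Each class in $O_{\mathcal A}$ has a representative preserving $K$, unique up to conjugation by $N$. This defines a homomorphism
$$\rho\colon O_{\mathcal A}\to\Xi,$$
which kills $D_{\mathcal A^-}$.

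**Step 3: the image of $D_{\mathcal A}$.** Consider the group of tuples $(\alpha,r_1,\dots,r_s)$ with $r_i\in R$ and $\alpha|_{R_i}=\mathrm{ad}(r_i)$. Setting $\sigma(V_i)=r_i\cdot V_i$ maps it to $\tilde\Xi$. Let $\tilde\Phi$ be its image, and let $\Phi$ be the image of $\tilde\Phi$ in $\Xi$. Clearly $\rho(D_{\mathcal A})\le\Phi$.

This inclusion has finite index. We may assume $K\in\mathcal F$, since otherwise $\Phi=1$. The tuples with $\alpha$ trivial modulo $R_K^0$ and all $r_i\in R_K^0$ form a finite-index subgroup. For these, $\alpha\times\mathrm{id}$ is an automorphism of $N$ equal to $\mathrm{ad}(r_i)$ on $N\cap V_i$. By (T2) applied to $T_c$, it extends to an element of $D(T)$ that induces $(\alpha,\sigma)$.

The group $\Phi$ is of type $F_\infty$. Indeed, each $R_i$ is a retract of $R$, so it is of type $F_\infty$, and its centre is finitely generated. The Fouxe-Rabinovitch group $\mathrm{Out}(R;\{R_i\}^t)$ acts cocompactly on the contractible spine of relative outer space. Its cell stabilisers are virtually products of groups $R_i^{n_i}/\mathrm{centre}(R_i)$ [GL1]. It is therefore of type $F_\infty$ [Ge, §7.3], and so is its preimage in $\mathrm{Aut}(R)$.

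The group $\tilde\Phi$ maps onto this preimage, with kernel a product of copies of $R$, one for each trivial $R_i$. Finally, the kernel of $\tilde\Phi\to\Phi$ is $R$ modulo a central subgroup. So $\Phi$ is of type $F_\infty$.

**Step 4: the kernel on $D(T)$.** Since $KZ(K)$ has finite index in $N$, a finite-index subgroup of this kernel is represented by automorphisms that are trivial on $K$, on $R$ and on $\Omega$. Their restrictions to $N$ lie in the cocycle group $Z^1(R;\mathrm{centre}(K))$, which is finitely generated abelian.

Suppose that such an automorphism is the identity on $N$. On $V_i$ it equals $\mathrm{ad}(n_i)$, where $n_i$ normalises $V_i$ and centralises $N\cap V_i$. So $n_i$ lies in the centre of $N\cap V_i$. Thus, in formula (2.1) for $T_c$, each $z_e$ is central in its edge group. Automorphisms of this form make up a finitely generated abelian group.

So the kernel is virtually polycyclic. With Step 3, this proves (b) and the first assertion of (d).

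**Step 5: proof of (c).** It suffices to treat $\varphi$ in a finite-index subgroup of $O_{\mathcal A}$. Indeed, $D_{\mathcal A}$ is normal, and right multiplication by a fixed element changes both sides of the inequality only up to $\lesssim$.

Suppose that $\varphi$ induces $(\alpha,\sigma)$ and preserves each $R$-orbit in $\Omega$, say $\sigma(V_i)=r_i\cdot V_i$. Define $\alpha_1\in\mathrm{Aut}(R)$ to be $\mathrm{ad}(r_i)^{-1}\alpha$ on $R_i$ and the identity on $F$. It is induced by an automorphism of $Y$ that fixes the $V_i$. Hence $\rho(\varphi)\in\Phi\cdot\mathrm{Stab}(Y)$.

The tree $T$ is determined by $T_c$ and the pair $\Omega\subseteq Y$. So $\rho^{-1}(\mathrm{Stab}(Y))$ preserves $T$. By Step 3, $D_{\mathcal A}\cdot\mathrm{Stab}(T)$ therefore has finite index in $O_{\mathcal A}$.

We may thus assume that $\varphi$ preserves $T$ and acts trivially on $T/P$. Lemma 4.4 and Step 1 give the required estimate on $P$. The other vertex groups of $J_{\mathcal A^-}$ are vertex groups of $J_{\mathcal A}$, so their lengths are unaffected.

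**Step 6: the second assertion of (d).** Here $O_{\mathcal A}=O$. There are two cases.

*Case 1: $S_K$ fixes no edge of $T_1$.* By Lemma 3.1(b), $K$ is elliptic. It fixes no edge, so it fixes a unique vertex $x$, and $N\le G_x$.

Let $V\in\Omega$, and suppose that $V\cap G_x=K$. Then $V$ is not elliptic, and $x$ lies in its minimal subtree. This subtree is admissible, since the edge groups of $J_{\mathcal A}$ are conjugate into $K$. Its edges $e$ at $x$ have $V$-stabiliser $K\cap G_e\in\mathcal F_{\le K}$. This contradicts (M), so $V\cap G_x\supsetneq K$.

Represent an element of $D(T_1)$ by an automorphism $\varphi$ that is the identity on $G_x$. Then $\varphi$ is trivial on $R$. For each $V\in\Omega$ we have $\varphi(V)\cap V\supsetneq K$, so $\varphi(V)=V$. Hence $\rho(D(T_1))=1$.

*Case 2: $S_K$ fixes an edge of $T_1$.* The centraliser of each edge group is then conjugate into $Z(S_K)=K$. So it is elliptic in $\mathcal T_w$ for every $w\in\Delta_K$.

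Represent the elements of $D(T_1)$ by automorphisms $\varphi$ with $g_x=1$, where $x$ is a vertex fixed by $S_K$. They fix $S_K$ pointwise, so they preserve $K$. They are trivial on $R$, because $n^{-1}\varphi(n)$ centralises $S_K$ for $n\in N$. By (2.1), for each fixed $g$ and each $w\in\Delta_K$, the length $|\varphi(g)|_w$ is bounded independently of $\varphi$.

After passing to finite index, we have $\varphi(V_i)=nV_in^{-1}$ with $n\in N$. By Corollary 4.3, there is $u\in V_i$ such that $|nu|_w$ is bounded for $w\in\Delta_K$. Project $u$ to an $N$-cocompact convex subcomplex containing $1$. By (S1), the gate lies at bounded distance from some $u_1\in N\cap V_i$. So $|nu_1|_w$ is also bounded for $w\in\Delta_K$.

By Lemma 3.1(a), the image of $nu_1$ in $R$ lies in a finite set. There are thus finitely many possibilities for each $\varphi(V_i)$, and these determine $\rho(\varphi)$. ∎

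Iterate (c) from $\mathcal A_v$ down to the empty family. Then pass from $O_{\mathcal A_v}$ to $O$, as at the start of Step 5. This gives the following.

**Corollary 6.3.** *For each $\varphi\in O$ there is $m\in D_{\mathcal A_v}$ with $\|\varphi m\|_w\lesssim\|\varphi\|_{\mathcal A_v,w}=\|\varphi m\|_{\mathcal A_v,w}$.*

## 7. Exceptional centralisers

Let $C\in\mathcal Z_v$ be exceptional, with centre $B$. Let $C_0\lhd C$ be the smallest normal subgroup that contains the edge groups of $\Lambda_C$ at $y$ and has free abelian quotient $L=C/C_0$. By Lemma 5.1, representatives of classes in $O$ that preserve $C$ also preserve $C_0$.

Replacing $C$ by $C_0$ in the graph of groups $\Lambda_C/G$ defines a subgroup $W$ such that
$$G=C*_{C_0}W,\quad\text{and each member of $\mathcal H$ is conjugate into $W$.}\tag{7.1}$$

Let $\mathrm{Cen}(C)$ be the group of automorphisms of $C$ of the form $c\mapsto cf(c)$ with $f\in\mathrm{Hom}(L,B)$. Such a map is invertible exactly when it is invertible on $\bar B=B/(B\cap C_0)\le L$.

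The image of $\mathrm{Cen}(C)$ in $\mathrm{GL}(\bar B)$ contains a congruence subgroup. The kernel is polycyclic: it maps to $\mathrm{Hom}(\bar B,B\cap C_0)$, with kernel contained in $\mathrm{Hom}(L/\bar B,B)$. Hence $\mathrm{Cen}(C)$ is of type $F_\infty$.

Extend the elements of $\mathrm{Cen}(C)$ by the identity on $W$, and let $M_C\le\mathrm{Out}(G;\mathcal H^t)$ be the resulting subgroup.

**Lemma 7.1.** *We have $M_C\le O$. Let $C_1$ be an exceptional centraliser that is not conjugate into $C$. Then $M_C$ acts by conjugation on the centre of $C_1$. If $C_1\in\mathcal Z_v$, it acts by conjugation on all of $C_1$.*

*Proof.* Consider the tree of (7.1). An element $c\in C\setminus C_0$ fixes a unique vertex, so $Z(c)\le C$. Together with Lemma 3.1(b), this shows that for each $K\in\mathcal F$, either $K$ or $S_K$ is conjugate into $W$. So $M_C$ preserves the class of $K$.

Pointwise stabilisers of lines are intersections of conjugates of $C$. Hence the centre $B_1$ of any exceptional $C_1=Z(x_1)$ is elliptic, by Lemma 3.2(c). If $B_1$ is not conjugate into $W$, then after conjugation it meets $C\setminus C_0$, and so $B\le C_1\le C$. In both cases the class of $C_1$ is preserved. This proves the first two assertions.

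If $C_1\in\mathcal Z_v$ is not conjugate into $C$, then $x_1$ lies in no conjugate of $C$, by Lemma 3.3. So $x_1$ fixes a unique vertex, of type $W$, and $C_1$ fixes it too. ∎

**Lemma 7.2.** *The subgroup $M_CD_{\mathcal A_v}$ is normal in $O$.*

*Proof.* Conjugating $M_C$ amounts to changing $W$ in (7.1). So let $\varphi_1,\varphi_2$ extend the same map $c\mapsto cf(c)$, using two such subgroups $W_1,W_2$. We must show that $\varphi=\varphi_1\varphi_2^{-1}$ represents an element of $D_{\mathcal A_v}$.

Put $\hat C=C\times B$ and
$$\hat G=G*_C\hat C=W_i*_{C_0}\hat C.$$
Define retractions $p_0,p_1\colon\hat G\to G$ by $p_0(c,b)=c$ and $p_1(c,b)=cb$. Define $h_i\in\mathrm{Aut}(\hat G)$ to be the identity on $W_i$ and to send $(c,b)$ to $(c,bf(cb))$. Then $p_0h_i=p_0$ and $p_1h_i=\varphi_ip_1$. So $h=h_1h_2^{-1}$ is the identity on $\hat C$, and it satisfies $p_0h=p_0$ and $p_1h=\varphi p_1$.

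Let $G$ act through $h$ on the Bass–Serre tree of $G*_C\hat C$. This action is relative to $\mathcal H$, since each $h_i$ acts by conjugation on the members of $\mathcal H$. Its edge groups have the form $G\cap yCy^{-1}$ with $y\in\hat G$. Since $1\times B$ centralises $C$, normal forms show that these are intersections of $G$-conjugates of $C$. So the action is over $\mathcal E_v$.

By Lemma 6.1, each vertex group $U$ of $J_{\mathcal A_v}$ is elliptic. If $h(U)\le xGx^{-1}$, then applying $p_0$ and $p_1$ gives
$$\varphi|_U=\mathrm{ad}\big(p_1(x)p_0(x)^{-1}\big).$$
Otherwise $U$ is conjugate into $\hat C$. Then $h|_U$ is a conjugation, and so is $\varphi|_U=p_1h|_U$. ∎

Fix $c_1,\dots,c_r\in C$ mapping to a basis of $L\otimes\mathbb Q$, such that $c_1,\dots,c_p$ lie in $B$ and map to a basis of $\bar B$.

**Lemma 7.3.** *For each $\varphi\in O$ there is $m\in M_C$ such that $\|\varphi m\|_w\lesssim\|\varphi\|_w$ and all $\ell_v(\varphi m(c_j))$ are bounded independently of $\varphi$.*

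*Proof.* By Lemma 4.1 and Corollary 4.3, choose a representative with $\varphi(C)=C$ and $|\varphi(g)|_w\lesssim\|\varphi\|_w$ for each fixed $g$.

Apply (S2) to $B$. For each $w\in\operatorname{supp}B$, there is a homomorphism $\lambda_w\colon C\to\mathbb Z$ with $\ell_w=|\lambda_w|$ on $C$. The tuple $\lambda=(\lambda_w)$ maps $B$ onto a finite-index subgroup of $\lambda(C)$. Note that $v\in\operatorname{supp}B$.

Let $d$ be the index in $L$ of the span of the $c_j$, and let $B^d$ be the group of $d$-th powers in $B$. Choose $\nu$ from a fixed finite subset of $\mathrm{GL}(\bar B)$, congruent modulo $d$ to the automorphism induced by $\varphi$. Choose $b_j\in B^d$ as follows.

- For $j\le p$, arrange that $\varphi(c_j)b_j$ maps to $\nu(\bar c_j)$ in $\bar B$. Then adjust $b_j$ by $(B\cap C_0)^d$ so that $\varphi(c_j)b_j$ lies in a fixed finite set.
- For $j>p$, arrange that $\lambda(\varphi(c_j)b_j)$ is bounded.

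There is $f\in\mathrm{Hom}(L,B)$ with $f(c_j)=\varphi^{-1}(b_j)$, because these values are $d$-th powers. Put $m(c)=cf(c)$. Since $\varphi m$ induces $\nu$ on $\bar B$, we have $m\in\mathrm{Cen}(C)$. Moreover, $\varphi m(c_j)=\varphi(c_j)b_j$ has bounded $\ell_v$.

Finally, $\varphi m=\varphi$ on $W$. For a fixed $c\in C$, the $d$-th power of $\varphi f(c)\in B$ is a fixed word in the $b_j$. We have $|\lambda_w(b_j)|\lesssim\|\varphi\|_w$, and $|b|_w\lesssim\ell_w(b)$ for $b\in B$. Hence $|\varphi m(c)|_w\lesssim\|\varphi\|_w$. Since $G$ is generated by finitely many elements of $C\cup W$, the estimate follows. ∎

## 8. A subgroup of finite index

Put
$$D^+=\prod_{v\in\Gamma}D_{\mathcal A_v},\qquad M=D^+\prod_CM_C,$$
where $C$ runs over representatives of the exceptional centralisers. Both groups are normal in $O$.

**Proposition 8.1.** *Fix $v\in\Gamma$. For each $\varphi\in O$ there is $m\in M$ such that $\|\varphi m\|_w\lesssim\|\varphi\|_w$ and $\|\varphi m\|_v$ is bounded independently of $\varphi$. Consequently, $M$ has finite index in $O$.*

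We use the relative version of Guirardel's structure theorem [Gu, Main Theorem and Theorem 5.1].

> Let a finitely generated group act minimally and nontrivially on an $\mathbb R$-tree, relative to finitely many subgroups. Suppose that arc stabilisers satisfy the ascending chain condition. Suppose also that stabilisers of unstable arcs are finitely generated and not conjugate to proper subgroups of themselves. Then either the group splits, relative to the given subgroups, over the stabiliser of an unstable arc or of an infinite tripod, or the tree is a graph of actions whose pieces are simplicial, axial, or of Seifert type.

Here an arc is *unstable* if some subarc has a larger stabiliser. An *axial* piece is a line with dense orbits. A piece of *Seifert type* is, modulo its kernel, dual to an arational measured foliation on a compact 2-orbifold.

*Proof of Proposition 8.1.* Apply the first assertion to each $v$ in turn. Lengths that are already bounded stay bounded, so each coset $\varphi M$ meets a fixed finite set. It thus suffices to prove the first assertion.

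Apply Lemma 7.3 to each conjugacy class of exceptional $C\in\mathcal Z_v$, and then apply Corollary 6.3. By Lemmas 7.1 and 3.4, the later modifications act by conjugation on each $C$ already treated. We obtain $\psi=\varphi m$ with $\|\psi\|_w\lesssim\|\varphi\|_w$ and
$$\|\psi\|_v\lesssim\|\psi\|_{\mathcal A_v,v},\qquad \ell_v(\psi(c_j))\text{ bounded for each such $C$ and all $j$.}\tag{8.1}$$

Suppose that a sequence $\psi_n$ satisfies (8.1), and that $\lambda_n=\|\psi_n\|_v\to\infty$. Let $T_n$ be the $G$-minimal subtree of $\mathcal T_v$, with the action twisted by $\psi_n$ and the metric divided by $\lambda_n$. Use base points from Lemma 4.1 to form an ultralimit $\mathbb R$-tree $T_\omega$.

The members of $\mathcal H$ and of $\mathcal F_v$ are elliptic in $T_\omega$. By (8.1), some vertex group $U$ of $J_{\mathcal A_v}$ is not. Let $V\ge U$ be a vertex group of $J_{\mathcal F_v}$, and let $T_V\subseteq T_\omega$ be its minimal subtree. We will derive a contradiction.

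**Step 1: long arcs of $\mathcal T_v$.** Let $c=c(G)$ be as in (S6). Let $\beta$ be an arc of the $G$-minimal subtree, let $\delta\le\epsilon_0\,\mathrm{length}(\beta)$, and suppose that $\beta^\delta$ is longer than $2c$. We claim that the elements of $G$ moving both ends of $\beta$ by at most $\delta$ lie in a group $E\in\mathcal E_v$ of one of two kinds:

- $E\in\mathcal F_v$, and $E$ fixes $\beta^{\delta+c}$;
- $E=Z(x)$, where $x$ is irreducible and its axis contains $\beta^{\delta+c}$.

By (S5), we may assume that these elements lie in the stabiliser $H$ of $\beta^\delta$. This is the intersection of $G$ with a parabolic subgroup, so it is convex-cocompact. By (S6), $Z(H)$ is not elliptic, and its minimal subtree contains $\beta^{\delta+c}$.

Let $H_1$ be the intersection of $Z(H)$ with the factor in (S2) that involves $v$. It is normal in $Z(H)$ and has the same minimal subtree. If $H_1=\langle x\rangle$, take $E=Z(x)$. Otherwise take $E=Z(H_1)=Z(H_1')\in\mathcal F_v$. This group is elliptic and commutes with $H_1$, so it fixes that subtree.

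**Step 2: arcs of $T_\omega$.** Let $\beta\subseteq T_\omega$ be an arc, and let $\epsilon>0$ be small. Apply Step 1 to arcs approximating $\beta$, with $\delta=\epsilon\lambda_n$, to get groups $E_n$. Let $E(\beta,\epsilon)$ be the set of elements lying in $\psi_n^{-1}(E_n)$ for $\omega$-almost all $n$.

The family $\mathcal E_v$ is closed under intersections and has chains of bounded length, so $E(\beta,\epsilon)\in\mathcal E_v$. Being finitely generated, it lies in $\psi_n^{-1}(E_n)$ for almost all $n$, with equality if it belongs to $\mathcal Z_v$. Hence:

- $E(\beta,\epsilon)$ contains every element moving both ends of $\beta$ by less than $\epsilon$;
- each member of $\mathcal F_v$ contained in $E(\beta,\epsilon)$ fixes $\beta^{2\epsilon}$;
- if $E(\beta,\epsilon)=C\in\mathcal Z_v$, then the minimal subtrees of $C$ in the $T_n$ are lines converging to a line $l_C\supseteq\beta^{2\epsilon}$. The group $C$ translates along $l_C$ by a homomorphism $\tau_C\colon C\to\mathbb R$.

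Put $E_\beta=\bigcap_\epsilon E(\beta,\epsilon)$. By Lemma 3.3, there are two possibilities. Either $G_\beta=E_\beta\in\mathcal F_v$, or
$$E_\beta=C\in\mathcal Z_v,\qquad\beta\subseteq l_C,\qquad G_\beta=\ker\tau_C.$$
If $C=Z(x)$ is generic, then $\ker\tau_C$ is $K_x$ or $C$.

The three sides of a tripod do not lie in one line. So the intersection of their groups $E_\beta$ belongs to $\mathcal F_v$, and it equals the stabiliser of the tripod.

If $C\ne C_1$ are exceptional members of $\mathcal Z_v$, then $l_C$ and $l_{C_1}$ share no arc. Indeed, $\psi_n(C)$ and $\psi_n(C_1)$ are centralisers of irreducible elements with bounded positive $\ell_v$. If their axes had a very long overlap, (S5) would make these elements commensurable.

Since $N(C)=C$, it follows that, for exceptional $C$, the stabiliser of $l_C$ is $C$, and every arc of $l_C$ has stabiliser $\ker\tau_C$.

**Step 3: decomposing $T_V$.** By Step 2 and Lemma 3.4, the $V$-stabiliser of an arc belongs to $\mathcal E_v$, unless the arc lies in $l_C$ for an exceptional $C\le V$ with $\tau_C\neq0$. Arcs of the latter kind are stable, as are arcs with stabiliser in $\mathcal Z_v$. So the $V$-stabilisers of unstable arcs and of infinite tripods belong to $\mathcal F_v$.

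Guirardel's theorem therefore applies to $T_V$, relative to the incident edge groups and to the conjugates of members of $\mathcal H$ in $V$. Its first alternative is excluded by (M). So $T_V$ is a graph of actions. We subdivide the simplicial pieces into arcs without interior branch points.

The incidence graph of the pieces and the points of $T_V$ is an admissible $V$-tree, which we call the *skeleton*.

**Step 4: Seifert pieces.** Let $Y$ be a piece of Seifert type that is not a line, and let $Q\le V$ be its stabiliser. The kernel $K$ of the action of $Q$ on $Y$ is an intersection of tripod stabilisers, so $K\in\mathcal F_v$.

Since $Q/K\le R_K$ is torsion-free, the orbifold is a surface. It is hyperbolic and is not a pair of pants. So it contains two intersecting essential simple closed geodesics.

Point stabilisers of $Y$ have trivial or peripheral image in $Q/K$. Each of the two geodesics therefore refines the skeleton, and hence refines $J_{\mathcal F_v}$. Collapsing all other edges gives two $K$-cyclic trees, and the edge groups of each are non-elliptic in the other. Since $Q\le V$ is elliptic in all $K$-free trees, this contradicts (NS$_K$).

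**Step 5: lines.** Every remaining non-simplicial piece $Y$ is a line with dense orbits. For $\beta\subseteq Y$, the group $V\cap E(\beta,\epsilon)$ contains arbitrarily small nontrivial translations of $Y$. So $Y=l_C$ for an exceptional $C\le V$ with $\tau_C\ne0$.

Now let $C\in\mathcal Z_v$ be any exceptional centraliser with $C\le V$ and $\tau_C\neq0$. By Step 2, a piece that shares an arc with $l_C$ is contained in $l_C$. So we may regard the $V$-translates of $l_C$ as pieces, discarding the pieces they contain.

Blow up $J_{\mathcal F_v}$ by the new skeleton, attaching the old edges at vertices that are points of $T_V$. Then collapse all edges not incident to the orbit of the vertex $l_C$. The result is a star tree at $C$, whose edge groups at that vertex equal $\ker\tau_C$.

By Lemma 5.1, $\tau_C$ vanishes on $C_0$. By (8.1), it also vanishes on the $c_j$. Hence $\tau_C=0$, a contradiction.

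We conclude that $T_V$ is an admissible simplicial $V$-tree over $\mathcal E_v$. Blowing up $J_{\mathcal F_v}$ by it gives a tree over $\mathcal E_v$ in which $U$ is not elliptic. This contradicts Lemma 6.1. ∎

## 9. Proofs of Theorems A and B

By Propositions 5.2 and 8.1, to prove that $\mathrm{Out}(G;\mathcal H^t)$ is of type $F_\infty$ it suffices to prove that $M$ is. We do this in three stages.

**Stage 1.** List representatives $K_1,\dots,K_n$ of $\mathcal F$ so that none is conjugate into an earlier one. Put
$$N_i=D_{\mathcal F_{\le K_i}}\lhd O,\qquad D_i=N_1\cdots N_i,\qquad D_0=1.$$
If $T$ is a tree over conjugates of $K_i$, then $D(T)\le N_i$. So repeated use of Proposition 6.2(a) gives
$$D_{\mathcal A}\le\prod_{K_i\in\mathcal A}N_i\qquad\text{for every closed }\mathcal A\subseteq\mathcal F_v.$$
In particular, the group $N_i^-=D_{(\mathcal F_{\le K_i})^-}$ lies in $D_{i-1}$, and $D_i=D_{i-1}D(T_{K_i})$.

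Let $\rho$ be the homomorphism of Proposition 6.2(d) for $K_i$. Then
$$\rho(D_{i-1})=\rho(D(T_{K_1}))\cdots\rho(D(T_{K_{i-1}}))$$
is finite. Hence $(N_i\cap D_{i-1})/N_i^-$ is virtually polycyclic.

The group $D_i/D_{i-1}$ is the quotient of $N_i/N_i^-$ by this normal subgroup. By Proposition 6.2(b), it is of type $F_\infty$. Therefore so is $D_n$.

**Stage 2.** By Proposition 6.2(b), each $D_{\mathcal A_v}/D_{\mathcal F_v}$ is virtually polycyclic. Since $D_{\mathcal F_v}\le D_n\le D^+$, the group $D^+/D_n$ is a product of finitely many virtually polycyclic normal subgroups. Hence $D^+$ is of type $F_\infty$.

**Stage 3.** List representatives $C_1,\dots,C_k$ of the exceptional centralisers so that none is conjugate into an earlier one. Put $M_0=D^+$ and $M_i=M_{i-1}M_{C_i}$. These groups are normal in $O$ by Lemma 7.2.

By Lemmas 3.2(c) and 7.1, $M_{i-1}$ acts by conjugation on the centre $B_i$ of $C_i$. Since $N(B_i)=Z(B_i)$, the kernel of the surjection
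$$\mathrm{Cen}(C_i)\to M_i/M_{i-1}$$
acts trivially on $B_i$. It therefore embeds in the finitely generated abelian group $\mathrm{Hom}(C_i/B_i,B_i)$. So $M_i/M_{i-1}$ is of type $F_\infty$, and so is $M=M_k$.

Finally, let $H\le G$ be finitely generated, possibly trivial. Its pointwise stabiliser in $\mathrm{Aut}(G)$ surjects onto $\mathrm{Out}(G;\{H\}^t)$ with kernel $Z(H)/Z(G)$. This kernel is of type $F_\infty$ by (S1). This completes the proof of Theorem A.

By Proposition 6.2(a), $M$ is generated by automorphisms of kinds (1) and (3). The reduction in Proposition 5.2 adds those of kind (2). Finitely many suffice by Theorem A. This proves Theorem B. ∎

## 10. Proof of Proposition C

A *Dehn twist* (a "DLS automorphism" in [F1]) is an automorphism of the form (2.1) for a one-edge splitting, in which $z=z_e$ lies in a vertex group adjacent to $e$. Trivial splittings give only inner automorphisms.

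Fix $n\ge6$. Let $\theta\colon F_2\to(\mathbb Z/n)^2$ be the mod $n$ abelianisation, let $L=\ker\theta$, and put
$$G=\{(a,b)\in F_2\times F_2:\theta(a)=\theta(b)\}.$$
This group is special, since it has finite index in a right-angled Artin group.

Outer automorphisms of $G$ that preserve $L\times1$ act on the abelianisation of $G/(L\times1)\cong F_2$. This defines a homomorphism $\eta$ from that subgroup to $\mathrm{GL}_2(\mathbb Z)$. The automorphisms $\mathrm{id}\times\alpha$ with $\theta\alpha=\theta$ preserve $G$ and its coarse median. Their images under $\eta$ form a congruence subgroup.

Let $\tau$ be a Dehn twist of a nontrivial splitting, with $z=(z_1,z_2)$, and suppose that $z_2\ne1$. The edge groups then have cyclic second projection, so $1\times L'$ fixes no edge. Hence $L\times1$ contains no hyperbolic element, since $1\times L'$ would fix its axis. Being finitely generated and normal, $L\times1$ acts trivially on the tree. It therefore commutes with $z$, so $z_1=1$ and $z_2\in L$.

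By (2.1), $\tau$ preserves both $L\times1$ and $1\times L$, and it does not change first coordinates. Moreover,
$$\eta(\tau)(u)=u+\chi(u)\,[z_2],$$
where $\chi\colon\mathbb Z^2\to\mathbb Z$ counts edges with sign. Here $[z_2]\in n\mathbb Z^2$, and $\chi([z_2])=0$ because $z$ is elliptic. So $\eta(\tau)$ is unipotent and congruent to the identity modulo $n$. If instead $z_2=1$, the symmetric argument gives $\eta(\tau)=1$.

Thus $\eta$ maps every Dehn twist into the normal closure of $\begin{pmatrix}1&n\\0&1\end{pmatrix}$ in $\mathrm{SL}_2(\mathbb Z)$. This normal closure has infinite index, because the quotient surjects onto the infinite $(2,3,n)$ triangle group. The proposition follows. ∎
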